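\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\debproof}{\noindent\textbf{Proof:} }
\newcommand{\finproof}{{\hfill \rule{5pt}{5pt}}\medskip}
\numberwithin{equation}{section}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}

\begin{center}
{\Large \textbf{Completeness of the Bethe ansatz\\[2mm] for the eight-vertex and $\ZZ_N$ elliptic chains}}

\vspace{6mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the joint eigenvalues of the $\ZZ_N$ elliptic chain correspond bijectively, with the right multiplicities, to the solutions of the Bethe equations in Wronskian form. The length, the twist and the inhomogeneities are arbitrary, and the anisotropy is any non-torsion point of the elliptic curve. The proof starts from the twisted traces of fused Lax matrices and identifies their spectrum with a union of punctual Quot schemes.
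\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Baxter reduced the eigenvalue problem of the eight-vertex model, or XYZ chain, to a difference equation for a theta function \cite{Bax}. The zeros of this function obey the Bethe equations. Belavin's $\ZZ_N$ generalization \cite{Bel} admits a nested Bethe ansatz when $N$ divides the number $L$ of sites \cite{HSY}. The \emph{completeness problem} asks whether every eigenvalue is obtained in this way, which solutions of the equations must be retained, and how many states each of them represents. Baxter's derivation assumes that an auxiliary matrix is invertible, and the arguments for completeness in \cite{Bax02} stop short of a proof.

For the rational $gl_N$ chain the problem was solved by Mukhin, Tarasov and Varchenko \cite{MTV1,MTV2}, see also \cite{CLV}: the spectrum is a fibre of a discrete Wronski map. Elliptic Wronskian relations were written down in \cite{KLWZ} and explored for the eight-vertex model in \cite{BM}. The strongest elliptic completeness theorem known to us is due to Niccoli and Terras \cite{NT}. It uses separation of variables, holds for $N=2$ and generic inhomogeneities, and excludes the periodic chain of even length. To our knowledge the problem has thus remained open for homogeneous chains, for Baxter's original periodic chain of even length, and for $N\ge3$.

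We treat all these cases together. The fused transfer matrices we use resemble the twisted trace of Avan, Frappat, Rossi and Sorba \cite{AFRS}, which they devised to construct ${\cal W}_{q,p}$ algebras. One multiplies Lax matrices at arguments spaced by the anisotropy $\eta$, inserts a quasi-periodicity matrix of the $R$-matrix, and takes the trace. A shift by a period then acts under the trace as a conjugation. A similar mechanism appears here at level zero, with the antisymmetrizer in place of their permutation operator. It puts the three shifts $1$, $\tau$ and $\eta$ on the same footing: they act on the solutions of Baxter's equation and commute up to roots of unity, which are fixed by the length and the twist.

The argument has two parts. We first study Wronskians of theta functions and of their unipotent extensions. They are parametrized by a punctual Quot scheme, which is irreducible by a theorem of Ellingsrud--Lehn and Baranovsky \cite{EL,Bar}. We then attach a vector bundle on an elliptic curve to each generic eigenvalue. Compactness of the space of inhomogeneities freezes its Bloch factors, and a dimension count shows that they all coincide. No $Q$-operator is needed.

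The main result is Theorem \ref{thmmain}, valid whenever $\eta$ is not a torsion point. Baxter's equation itself is established for \emph{every} $\eta$ in Theorem \ref{thmbax}, and Theorem \ref{thmvec} counts the eigenvectors. The use of a Wronski map, and of the Gorenstein property of its fibres, is borrowed from \cite{MTV1,MTV2}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The $\ZZ_N$ elliptic chain and its twisted traces}

This section fixes the notation and collects known facts in the form we need.

\subsection{Definition of the $R$-matrix}

Let $N\ge2$, $\omega=e^{2i\pi/N}$, ${\rm Im}\,\tau>0$ and $\Gamma=\ZZ+\ZZ\tau$. We call $\eta\in\CC$ \emph{non-torsion} if no nonzero integer multiple of $\eta$ lies in $\Gamma$. On the basis $(v_j)_{j\in\ZZ_N}$ of $\CC^N$ set $gv_j=\omega^jv_j$, $hv_j=v_{j-1}$ and $Jv_j=v_{-j}$. For $\alpha\in\ZZ_N^2$ put $I_\alpha=g^{\alpha_2}h^{\alpha_1}$ and
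\[
\theta_\alpha(u)=\sum_{s\in\ZZ+\frac12+\frac{\alpha_1}N}\exp\Big(i\pi s^2\tau+2i\pi s\big(u+\tfrac12+\tfrac{\alpha_2}N\big)\Big),\qquad \theta=\theta_{(0,0)} .
\]
The $R$-matrix is
\begin{equation}
R(u)=\frac{\theta(\eta)}N\sum_{\alpha\in\ZZ_N^2}\frac{\theta_\alpha(u+\eta/N)}{\theta_\alpha(\eta/N)}\;I_\alpha\otimes I_\alpha^{-1}.
\end{equation}
It is entire in $(u,\eta)$ and reduces to $\theta(u)$ at $\eta=0$. With $P$ the permutation operator, one has \cite{Bel,RT}:\\
-- Yang--Baxter equation:
\begin{equation}
R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v), \label{ybe}
\end{equation}
-- regularity and unitarity:
\begin{equation}
R(0)=\theta(\eta)P,\qquad R_{12}(u)R_{21}(-u)=\theta(\eta+u)\theta(\eta-u), \label{unit}
\end{equation}
-- degeneration:
\begin{equation}
R(\eta)P=R(\eta),\qquad PR(-\eta)=-R(-\eta), \label{degen}
\end{equation}
-- symmetry:
\begin{equation}
[R(u),I_\alpha\otimes I_\alpha]=0,\qquad R_{21}(u)=(J\otimes J)R_{12}(u)(J\otimes J), \label{sym}
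\end{equation}
-- quasi-periodicity:
\begin{equation}
R_{12}(u+1)=-g_1^{-1}R_{12}(u)g_1,\qquad R_{12}(u+\tau)=-e^{-i\pi\tau-2i\pi(u+\eta/N)}\,h_1^{-1}R_{12}(u)h_1. \label{qp}
\end{equation}

\subsection{Definition of the twisted traces}

The space of states is $V=(\CC^N)^{\otimes L}$, with sites $\bar1,\dots,\bar L$. Choose inhomogeneities $\xi\in\CC^L$ and a twist $K=I_\gamma$, $\gamma\in\ZZ_N^2$. The chain is periodic if $\gamma=0$ and homogeneous if $\xi=0$. Set
\[
T_a(u)=K_aR_{a\bar L}(u-\xi_L)\cdots R_{a\bar1}(u-\xi_1),\qquad \varphi(u)=\prod_{j=1}^L\theta(u-\xi_j).
\]
Writing $\Lambda^k=\Lambda^k\CC^N$, we define $w_0=\varphi$ and
\begin{equation}
w_k(u)=\frac{\Tr_{\Lambda^k}\big[T_1(u)T_2(u-\eta)\cdots T_k(u-(k-1)\eta)\big]}{\varphi(u-\eta)\cdots\varphi(u-(k-1)\eta)},\qquad 1\le k\le N. \label{wk}
\end{equation}
The operator $w_1$ is the usual transfer matrix. The following properties are standard, see \cite{Che} for fusion and \cite{WYCS} for identities of the type (\ref{fus}). We include a proof because the normalizations matter.

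\begin{thm}\label{thmw}
1) The $w_k(u)$ are entire in $(u,\xi,\eta)$ and commute for all $k$ and $u$. One has $w_N(u)=\det K\,\varphi(u+\eta)$. At $\eta=0$, $w_k=\Tr_{\Lambda^k}(K)\,\varphi$.\\
2) If $\sum\xi_j=0$, then
\begin{equation}
\begin{aligned}
w_k(u+1)&=(-1)^L\omega^{-k\gamma_1}w_k(u),\\
w_k(u+\tau)&=(-1)^L\omega^{k\gamma_2}e^{-i\pi L\tau-2i\pi L(u+k\eta/N)}w_k(u).
\end{aligned}\label{mult}
\end{equation}
3) For $0\le k<N$ and all $j$,
\begin{equation}
w_1(\xi_j)\,w_k(\xi_j-\eta)=\varphi(\xi_j-\eta)\,w_{k+1}(\xi_j). \label{fus}
\end{equation}
4) Up to a conjugation on the site $\bar j$, the shift $\xi_j\to\xi_j-1$ multiplies $w_k(u)$ by $-1$, and the shift $\xi_j\to\xi_j-\tau$ multiplies it by $-e^{-i\pi\tau-2i\pi(u-\xi_j+k\eta/N)}$. Exchanging $\xi_j$ and $\xi_{j+1}$ conjugates all $w_k$ by the operator
\begin{equation}
S_j(\xi)=PR(\xi_{j+1}-\xi_j)/\theta(\eta+\xi_{j+1}-\xi_j) \label{Sj}
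\end{equation}
on the two sites concerned, whenever this operator is defined and invertible.
\end{thm}

\debproof By continuity we may take $\eta$ generic. The image of $R(-\eta)$ is then $\Lambda^2$, by (\ref{degen}) and because $R(-\eta)/\theta(\eta)\to P-1$ as $\eta\to0$. By (\ref{ybe}), $R_{1\bar j}(u)R_{2\bar j}(u-\eta)$ preserves $\Lambda^2$. Hence
\[
\Pi_k(u)=R_{1\bar j}(u)\cdots R_{k\bar j}(u-(k-1)\eta)
\]
preserves $\Lambda^k$, and by (\ref{sym}) so does the same product with $R_{\bar ja}$ in place of $R_{a\bar j}$. The product of $R$-matrices that exchanges two fused monodromy matrices therefore restricts to $\Lambda^k\otimes\Lambda^l$. It is generically invertible, so the traces commute.

At $u=i\eta$, $0<i<k$, the product $\Pi_k(u)$ contains the factor $\theta(\eta)P_{i+1,\bar j}R_{i,i+1}(\eta)$, and so kills $\Lambda^k$. By (\ref{qp}) its restriction to $\Lambda^k$ is divisible by $\prod_{0<i<k}\theta(u-i\eta)$. The quotient obeys (\ref{qp}) with $k\eta/N$ in place of $\eta/N$. For $k=N$ it is therefore $c\,\theta(u+\eta)$, where $c$ commutes with $g$ and $h$ and is a scalar. Multiplying $\Pi_N(u)$ by $R_{\bar jN}((N-1)\eta-u)\cdots R_{\bar j1}(-u)$ and using (\ref{unit}), (\ref{sym}) gives $c^2=1$. Since $c=1$ at $\eta=0$, we obtain 1).

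Statement 2) follows from (\ref{qp}), cyclicity of the trace, $gKg^{-1}=\omega^{-\gamma_1}K$ and $hKh^{-1}=\omega^{\gamma_2}K$. Statement 4) follows from (\ref{qp}), (\ref{sym}) and (\ref{ybe}).

Finally, $R_{1\bar j}(0)R_{2\bar j}(-\eta)=\theta(\eta)R_{21}(-\eta)P_{1\bar j}$, so $T_1(\xi_j)T_2(\xi_j-\eta)$ has its image in $\Lambda^2\otimes V$. Thus $T_1(\xi_j)\cdots T_{k+1}(\xi_j-k\eta)$ maps $\CC^N\otimes\Lambda^k\otimes V$ into $\Lambda^{k+1}\otimes V$. Its traces over $\CC^N\otimes\Lambda^k$ and over $\Lambda^{k+1}$ agree, which is (\ref{fus}). \finproof

A translation of $u$ allows us to assume from now on that $\xi$ lies in $H=\{\sum\xi_j=0\}$. An \emph{eigenvalue} is a tuple $\lambda=(\lambda_0,\dots,\lambda_N)$ of functions such that the operators $w_k(u)-\lambda_k(u)$ have a common null vector. Its \emph{multiplicity} is the dimension of the joint generalized eigenspace. Eigenvalues of commuting matrices, counted with multiplicity, vary continuously with the parameters.

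Let $\Theta_k$ be the $L$-dimensional space of entire functions obeying (\ref{mult}). For fixed $\eta$, let
\[
\Sigma\subset\PP(\Theta_0\oplus\dots\oplus\Theta_N)
\]
be the set of classes of all eigenvalues, for all $\xi\in H$. The pairs $(\xi,[\lambda])$ form an analytic set, which is compact modulo $\Gamma^L\cap H$ by statement 4). Hence $\Sigma$ is a projective variety. Every point of $\PP(\Theta_0)=\PP^{L-1}$ is of the form $[\varphi]$. By 4) and continuity, the classes $[\lambda]$ and their multiplicities depend on $\xi$ only through $[\varphi]$. So the spectrum at $\xi$ is exactly the fibre of $\Sigma\to\PP^{L-1}$ over $[\varphi]$.

Translating $u$ and then restoring $\sum\xi_j=0$ by means of 4), we also see that
\begin{equation}
\lambda_k(u)\mapsto\lambda_k(u+1/L),\qquad \lambda_k(u)\mapsto e^{2i\pi(u+k\eta/N)}\lambda_k(u+\tau/L) \label{heis}
\end{equation}
preserve $\Sigma$ and the multiplicities.

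%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The elliptic Wronski map}

Three integers govern the construction:
\begin{equation}
d=\gcd(N,L,\gamma_1,\gamma_2),\qquad n=N/d,\qquad m=N/\gcd(N,\gamma_1,\gamma_2).
\end{equation}
Note that $m$ divides $n$, and that $K^m$ is a scalar.

\subsection{A third quasi-periodicity matrix}

A \emph{triple} consists of invertible matrices $A,B,C$ of the same size such that
\begin{equation}
BA=\omega^LAB,\qquad CA=\omega^{\gamma_1}AC,\qquad CB=\omega^{-\gamma_2}BC. \label{triple}
\end{equation}
An integral alternating form on $\ZZ^3$ involves only two coordinates in a suitable basis, so the finite Stone--von Neumann theorem applies. Irreducible triples have size $n$. Up to isomorphism, any two of them differ by a rescaling $(\chi_1A,\chi_2B,\chi_3C)$. Exactly $n^2$ rescalings preserve the isomorphism class.

Put $\epsilon_i=(-1)^{L+(N+1)\gamma_i}$. An irreducible triple $\rho=(A,B,C)$ is \emph{balanced} if
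\begin{equation}
(\det A)^d=\epsilon_1,\qquad(\det B)^d=\epsilon_2,\qquad(\det C)^d=(\det K)^{-1}. \label{bal}
\end{equation}
It is \emph{admissible} if, in addition, the scalars $C^m$ and $K^{-m}$ are equal. We fix one representative in each of the finitely many isomorphism classes of balanced triples.

Conjugation by words in $A,B$ multiplies $C$ by any $m$-th root of unity, and words in $g,h$ do the same for $K$. Hence $C^m=K^{-m}$ implies the last condition in (\ref{bal}). It follows that there are $N^2m/n^2=d^2m$ admissible triples, and that the rescalings $A\to\omega A$, $B\to\omega B$ permute them transitively.

A triple is \emph{normal} if $C$ is diagonalizable and the eigenvalues of $A$ and $B$ have modulus one. Balanced triples are normal. Since $A^N$ and $B^N$ commute with the whole triple, so do the unipotent parts of $A$ and $B$. The semisimple parts act completely reducibly, because they generate a finite group modulo scalars on each joint eigenspace of their $N$-th powers. A normal triple thus decomposes as
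\begin{equation}
\bigoplus_{i=1}^s\big(A_i\otimes e^{X_i},\;B_i\otimes e^{Y_i},\;C_i\otimes1\big), \label{blocks}
\end{equation}
with $\rho_i=(A_i,B_i,C_i)$ irreducible and normal, and $X_i,Y_i$ commuting nilpotent matrices of some size $d_i$.

A triple acts on vector functions by
\begin{equation}
\hat aF(u)=A^{-1}F(u+1),\qquad \hat bF(u)=B^{-1}F(u+\tau),\qquad \hat cF(u)=CF(u-\eta). \label{hat}
\end{equation}
More generally, a \emph{module} is a holomorphic vector bundle on $\CC$ with invertible lifts $\hat a,\hat b,\hat c$ of these three translations, obeying the same commutation relations as (\ref{hat}). The next lemma is a variant of the classification of homogeneous bundles, cf.\ \cite{Muk}.

\begin{lemm}\label{lemrig}
Let $\eta$ be non-torsion. Every module is isomorphic to the module of a normal triple. Every meromorphic matrix function intertwining the operators (\ref{hat}) of two normal triples is constant.
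\end{lemm}

\debproof Consider bundles on $E'=\CC/N\Gamma$ given by constant commuting factors of automorphy $A',B'$, with $A'$ diagonalizable and all eigenvalues of modulus one. A holomorphic map $\Phi$ between two of them is constant. Indeed, the first period gives a Fourier expansion $\Phi=\sum\Phi_te^{itu}$ with $t$ real. The second gives $e^{itN\tau}\Phi_t=B'_2\Phi_t(B'_1)^{-1}$, which forces $t=0$ if $\Phi_t\ne0$.

A module descends to $E'$ through $\hat a^N,\hat b^N$, and the resulting bundle is isomorphic to its translate by $\eta$. Some nonzero multiple of $\eta$ then fixes the class of each indecomposable summand, and hence its determinant. Since $\eta$ is non-torsion, each summand has degree zero. By Atiyah's classification \cite{Ati}, an indecomposable bundle of degree zero is the product of a unitary flat line bundle and a bundle with $A'=1$ and $B'$ a unipotent Jordan block. The previous paragraph now shows that $\hat a,\hat b,\hat c$ are given by constant matrices.

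The poles of a meromorphic intertwiner form a finite subset of $\CC/\Gamma$ invariant under $\eta$, so there are none. Both assertions are thus proved with ``$A$ diagonalizable'' in place of ``$C$ diagonalizable''.

To pass between the two conditions, multiply by $e^{uZ}$, with $Z$ nilpotent and commuting with the triple. This changes $(A,B,C)$ into $(Ae^Z,Be^{\tau Z},Ce^{\eta Z})$. One takes for $Z$ a multiple of the logarithm of the unipotent part of $C$, or of $A$. A constant intertwiner also intertwines these matrices $Z$, so it is left unchanged. \finproof

\subsection{The Bethe equations in Wronskian form}

Set $\mu(u)=e^{-2i\pi L(u+\tau/2)/N}$ and $u_j=u+(\frac{N+1}2-j)\eta$. Given a triple, consider entire vector functions such that
\begin{equation}
Q(u+1)=AQ(u),\qquad Q(u+\tau)=\mu(u)BQ(u). \label{Q}
\end{equation}
The functions $Q_j(u)=C^jQ(u_j)$, $j\in\ZZ$, satisfy
\begin{equation}
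\hat aQ_j=\omega^{j\gamma_1}Q_j,\qquad \hat bQ_j=\omega^{-j\gamma_2}\mu(u_j)Q_j,\qquad \hat cQ_j=Q_{j+1}. \label{gen}
\end{equation}
\emph{Baxter's equation} with coefficients $\lambda$ is
\begin{equation}
\sum_{k=0}^N(-1)^k\lambda_k(u)\,C^kQ(u_k)=0. \label{TQ}
\end{equation}
If the triple has size $N$, then $Q$ satisfies (\ref{TQ}) with coefficients
\begin{equation}
W_k=\det(Q_0,\dots,Q_{k-1},Q_{k+1},\dots,Q_N). \label{W}
\end{equation}
By (\ref{gen}), the $W_k$ obey the two rules (\ref{mult}) with extra factors $\epsilon_1\det A$ and $\epsilon_2\det B$ respectively. Moreover
\begin{equation}
W_N(u)=(\det C)^{-1}W_0(u+\eta). \label{WN}
\end{equation}

Now let $\rho=(A,B,C)$ be irreducible. On entire functions $\CC\to\CC^n$ we have two commuting operators
\[
af(u)=A^{-1}f(u+1),\qquad bf(u)=\mu(u)^{-1}B^{-1}f(u+\tau).
\]
Let $\Theta_\rho$ be the space of their common fixed vectors, which are vector theta functions. Let $\cF_\rho\supset\Theta_\rho$ be the space of functions killed by a power of $a-1$ and by a power of $b-1$. We denote by $\cQ_\rho^l$ the reduced variety of $l$-dimensional subspaces $U\subset\cF_\rho$ stable under $a$ and $b$.

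\begin{lemm}\label{lemquot}
$\cQ_\rho^l$ is an irreducible projective variety of dimension $rl-1$, where $r=L/d$. Together with its Pl\"ucker line bundle, it depends only on $r$ and $l$.
\end{lemm}

\debproof $\Theta_\rho$ is the space of sections of a bundle of degree $nL/N=r$ on $\CC/\Gamma$. Its pull-back to $\CC/N\Gamma$ is a sum of positive line bundles, so $\dim\Theta_\rho=r$ by Riemann--Roch.

Put $p_2=-\frac N{2i\pi L}\partial_u$ and $p_1=u-\tau p_2$. Conjugation by $a$ shifts $(p_1,p_2)$ by $(1,0)$, and conjugation by $b$ shifts it by $(0,1)$. Applying ordered polynomials in $p_1,p_2$ to $\Theta_\rho$ gives a map $\CC[p_1,p_2]\otimes\Theta_\rho\to\cF_\rho$, under which $x=\log a$ and $y=\log b$ act as $\partial/\partial p_1$ and $\partial/\partial p_2$. This map of torsion $\CC[[x,y]]$-modules is bijective on socles, and its source is an injective module. It is therefore an isomorphism.

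By duality, $\cQ^l_\rho$ is the variety of quotients of length $l$ of $\CC[[x,y]]^r$. This punctual Quot scheme is irreducible of dimension $rl-1$ \cite{EL,Bar}. \finproof

A basis of $U\in\cQ^l_\rho$ forms a function $Q:\CC\to\CC^n\otimes\CC^l$, which obeys (\ref{Q}) for a triple $(A\otimes e^X,B\otimes e^Y,C\otimes1)$. For $l=d$ this triple has size $N$, and (\ref{W}) defines a tuple $W(U)=(W_0,\dots,W_N)$. A change of basis multiplies it by the $n$-th power of the determinant.

\begin{lemm}\label{lemuni}
Let $\eta$ be non-torsion, let $\rho,\rho'$ be balanced, and let $U\in\cQ^d_\rho$. Then $W_0\ne0$. The space of solutions in $\cF_{\rho'}$ of Baxter's equation with coefficients $W(U)$ is $U$ if $\rho'=\rho$, and is zero otherwise.
\end{lemm}

\debproof Suppose $W_0=0$. Some $Q_{l+1}$ with $l<N$ is then a meromorphic combination of $Q_1,\dots,Q_l$. By (\ref{gen}), these functions span a proper subbundle which is a module. By Lemma \ref{lemrig} it is a constant subspace, stable under the triple. It is then stable under the semisimple parts, so it has the form $\CC^n\otimes M$ with $M\ne\CC^d$. This contradicts the independence of the basis of $U$.

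The solutions in $\cF_{\rho'}$ form a space stable under $a$ and $b$, by (\ref{mult}). So a nonzero solution lies in some $U'\in\cQ^l_{\rho'}$ consisting of solutions. Let $Q'$ be formed from a basis of $U'$. The sequences $Q_j$ and $Q'_j$ obey the same recurrence of order $N$, and $Q_1,\dots,Q_N$ are independent. There is thus a meromorphic matrix sending $Q_j$ to $Q'_j$ for all $j$. It is an intertwiner by (\ref{gen}), hence constant. By Schur's lemma $\rho'=\rho$ and the matrix acts on the second tensor factor only. This means $U'\subset U$. \finproof

For $\eta$ non-torsion and $\rho$ balanced, we thus have an everywhere defined \emph{Wronski map}
\[
\pi_\rho:\cQ^d_\rho\to\PP(\Theta_0)=\PP^{L-1},\qquad U\mapsto[W_0].
\]
It is given by sections of the $n$-th power of the Pl\"ucker bundle, so it is finite. It is surjective since $\dim\cQ^d_\rho=L-1$. The \emph{Bethe equations} are $\pi_\rho(U)=[\varphi]$, that is, in a suitable basis of $U$,
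\begin{equation}
\det\Big(C\,Q\big(u+\tfrac{N-1}2\eta\big),\;C^2Q\big(u+\tfrac{N-3}2\eta\big),\;\dots,\;C^NQ\big(u-\tfrac{N-1}2\eta\big)\Big)=\varphi(u), \label{BE}
\end{equation}
where $C$ stands for $C\otimes1$. The \emph{multiplicity} of a solution $U$ is the local degree of $\pi_\rho$ at $U$, namely the number of solutions near $U$ after a small generic perturbation of $\varphi$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completeness of the Bethe equations}

\subsection{From eigenvalues to Wronskians}

In the three lemmas of this subsection, $\eta$ is fixed and non-torsion.

\begin{lemm}\label{lembun}
Assume that $\xi_i-\xi_j\notin\{0,\pm\eta\}+\Gamma$ for $i\ne j$. For each eigenvalue $\lambda$ there exist a normal triple of size $N$ and a function (\ref{Q}) such that $W_k=\lambda_k$ for all $k$. The determinants of $A,B,C$ are $\epsilon_1,\epsilon_2,(\det K)^{-1}$.
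\end{lemm}

\debproof Over the field of meromorphic functions, take the vector space with generators $Q_j$, $j\in\ZZ$, and relations
\[
r_i:\qquad\sum_{k=0}^N(-1)^k\lambda_k(u-i\eta)\,Q_{i+k}=0,\qquad i\in\ZZ .
\]
It has the basis $Q_1,\dots,Q_N$. By (\ref{mult}), the formulas (\ref{gen}) define semilinear bijections $\hat a,\hat b,\hat c$ of this space. Let $\cE_i$ be the sheaf generated by $Q_i,\dots,Q_{i+N}$ over the holomorphic functions. It is coherent and torsion free, hence a vector bundle. It is stable under $\hat a$ and $\hat b$, and $\hat c\,\cE_0=\cE_1$.

We claim that $\cE_0=\cE_1$. Away from the zeros of $\varphi$, this is read off from $r_0$ and $r_1$. Let $z$ be a zero of $\varphi$; it is simple. In the relation $\varphi(u-\eta)r_0+\lambda_1(u)r_1$, the coefficients of $Q_1,\dots,Q_N$ vanish at $z$, by (\ref{fus}) and (\ref{mult}). Dividing by $\varphi(u)$ gives a relation holomorphic at $z$, in which $Q_0$ and $Q_{N+1}$ have coefficients $\varphi(u-\eta)$ and $(-1)^N\det K\,\lambda_1(u)$. Neither vanishes at $z$, because
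\[
\lambda_1(z)\lambda_{N-1}(z-\eta)=\det K\,\varphi(z-\eta)\varphi(z+\eta)\ne0 .
\]
The claim follows, and $\cE_0$ is a module.

Lemma \ref{lemrig} identifies $\cE_0$ with the module of a normal triple. The $Q_j$ then come from a function (\ref{Q}), and $r_0$ shows that $W_k=\kappa\lambda_k$ with $\kappa\ne0$ meromorphic. By (\ref{mult}) and (\ref{WN}), the shifts by $1,\tau,\eta$ multiply $\kappa$ by the constants $\epsilon_1\det A$, $\epsilon_2\det B$, $\det C\det K$. The divisor of $\kappa$ is invariant under these shifts, hence empty, and $\kappa$ is an exponential. The first two constants have modulus one, so $\kappa$ is constant. All three constants are therefore $1$, and we rescale $Q$ to get $\kappa=1$. \finproof

The identities (\ref{fus}) do not force the triple to have a single block in (\ref{blocks}). To obtain this we let $\xi$ vary.

\begin{lemm}\label{lemfin}
Up to isomorphism, there are only finitely many irreducible normal triples $\rho$ such that Baxter's equation has a nonzero solution in $\Theta_\rho$ for some $[\lambda]\in\Sigma$.
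\end{lemm}

\debproof Fix a balanced $\rho_0=(A,B,C)$ and consider all its rescalings by $\chi\in(\CC^*)^3$. Multiplying a solution by $e^{tu}$ replaces $\chi$ by $(e^t\chi_1,e^{t\tau}\chi_2,e^{t\eta}\chi_3)$. The existence of a solution thus depends only on the class of $\chi$ in
\[
G=(\CC^*)^3/\{(e^t,e^{t\tau},e^{t\eta})\}\simeq\CC^2/\big(\ZZ(1,0)+\ZZ(0,1)+\ZZ(\tau,\eta)\big).
\]
Each class has exactly one representative with $|\chi_1|=|\chi_2|=1$. So it suffices to show that the set $G_0\subset G$ of classes which occur is finite.

Each class also has a representative with $\chi_1=1$ and $\chi_2=e^{-2i\pi Lv/N}$, where $v$ lies in a fixed compact set. The theta functions for this triple are $f(u+v)$, $f\in\Theta_{\rho_0}$, and (\ref{TQ}) becomes
\[
\sum_{k=0}^N(-\chi_3)^k\lambda_k(u)\,C^kf(u_k+v)=0 .
\]
Solvability is a rank condition, and defines a closed analytic subset of $\Sigma\times G$. Suppose $\chi_3\to0$ along a sequence in this subset. Since $\Sigma$ and $\PP(\Theta_{\rho_0})$ are compact, we obtain in the limit $\lambda_0(u)f(u_0+v)=0$ with $\lambda_0\neq0$ and $f\ne0$, which is absurd. The same argument with $\lambda_N$ excludes $\chi_3\to\infty$. The subset is therefore compact, and so $G_0$ is a compact analytic subset of the noncompact surface $G$.

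It remains to see that a holomorphic map from a compact connected Riemann surface to $G$ is constant. The differentials of the two coordinates of $\CC^2$ pull back to holomorphic forms with classes $\alpha+\tau\beta$ and $\alpha'+\eta\beta$, where $\alpha,\alpha',\beta$ are integral. Their cup product vanishes:
\[
\alpha\cdot\alpha'+\tau\,\beta\cdot\alpha'+\eta\,\alpha\cdot\beta=0 .
\]
As $\eta$ is non-torsion, $\alpha\cdot\beta=0$. The first form then has norm zero, so $\alpha=\beta=0$. The second form now has real periods, and vanishes too. \finproof

\begin{lemm}\label{lemone}
For $\xi$ in a dense subset of $H$, every eigenvalue is of the form $W(U)$ with $U\in\cQ^d_\rho$ and $\rho$ balanced.
\end{lemm}

\debproof Decompose the triple of Lemma \ref{lembun} as in (\ref{blocks}), so that $\sum d_i=d$. Since $W_0\ne0$, the components of $Q$ in the $i$-th block form a basis of a space $U_i\in\cQ^{d_i}_{\rho_i}$. This space consists of solutions of (\ref{TQ}), and it contains a nonzero element of $\Theta_{\rho_i}$. By Lemma \ref{lemfin}, only finitely many lists $(\rho_i,d_i)$ occur as $\xi$ varies.

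For each list, $[\varphi]=[W_0]$ lies in the image of a rational map from $\prod_i\cQ^{d_i}_{\rho_i}$ to $\PP^{L-1}$. By Lemma \ref{lemquot} this product has dimension $\sum_i(rd_i-1)=L-s$. Hence $s=1$ when $[\varphi]$ is outside a proper subvariety. The determinants in Lemma \ref{lembun} then say that $\rho_1$ is balanced. \finproof

We now let $\eta$ vary as well, in order to select the admissible triples.

\begin{thm}\label{thmbax}
Let $\eta\in\CC$ and $\xi\in H$ be arbitrary. For every eigenvalue $\lambda$, Baxter's equation (\ref{TQ}) has a nonzero solution in $\Theta_\rho$ for some admissible $\rho$.
\end{thm}

\debproof Identify the spaces $\Theta_k$ for different $\eta$ by translating $u$. Let $Z$ be the analytic set of all $(\xi,\eta,\lambda)$ with $\lambda$ an eigenvalue. Its projection to $H\times\CC$ is proper. By continuity of the eigenvalues, the preimage of a dense set is dense.

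For $\rho$ balanced, let $Z_\rho\subset Z$ be the closed analytic subset where (\ref{TQ}) has a nonzero solution in $\Theta_\rho$. By Lemma \ref{lemone} the finite union of the $Z_\rho$ is dense, so it equals $Z$.

At $\eta=0$ one has $\sum_k(-z)^k\lambda_k=\varphi\det(1-zK)=\varphi\,(1-z^mK^m)^{N/m}$. There (\ref{TQ}) forces $C^mK^m=1$. If $\rho$ is not admissible, $Z_\rho$ thus projects onto a proper analytic subset of $H\times\CC$. The union of the $Z_\rho$ with $\rho$ admissible is therefore dense, and equals $Z$. \finproof

\subsection{The spectrum}

\begin{thm}\label{thmmain}
Let $N\ge2$, $L\ge1$, $\gamma\in\ZZ_N^2$ and $\xi\in H$ be arbitrary, and let $\eta$ be non-torsion.\\
1) The map $U\mapsto W(U)$, normalized by $W_0=\varphi$, is a bijection from the solutions of the Bethe equations (\ref{BE}), with $\rho$ running over the $d^2m$ admissible triples, onto the joint eigenvalues of the $w_k$.\\
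2) The multiplicity of the eigenvalue $W(U)$ is $n/m$ times the multiplicity of $U$.\\
3) For each admissible $\rho$ there are $N^{L-1}/d$ solutions, counted with multiplicity.
\end{thm}

\debproof 1) Let $\Sigma_\rho$ be the image of $\cQ^d_\rho$ under $U\mapsto[W(U)]$. By Lemmas \ref{lemquot} and \ref{lemuni}, these maps are injective, and the $\Sigma_\rho$ are pairwise disjoint irreducible projective varieties of dimension $L-1$. We must show that
\begin{equation}
\Sigma=\bigsqcup_{\rho\ \rm admissible}\Sigma_\rho . \label{union}
\end{equation}
By Theorem \ref{thmbax} and Lemma \ref{lemuni}, the triple in Lemma \ref{lemone} is admissible. A dense subset of $\Sigma$ thus lies in the right hand side, which is closed. This gives one inclusion.

Since $\Sigma$ maps onto $\PP^{L-1}$, it meets some $\Sigma_\rho$ in dimension $L-1$, and so contains it by irreducibility. Now consider the substitutions
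\[
Q(u)\mapsto Q(u+1/L),\qquad Q(u)\mapsto e^{2i\pi u/N}Q(u+\tau/L).
\]
They replace $(A,B,C)$ by $(A,\omega^{-1}B,C)$ and $(\omega A,B,C)$ respectively, and they act on the $W_k$ by (\ref{heis}). They thus preserve $\Sigma$ and permute the admissible $\Sigma_\rho$ transitively. This proves (\ref{union}).

2), 3) The multiplicity of an eigenvalue is upper semicontinuous on $\Sigma$ for the Zariski topology. Let $\nu$ be its generic value on $\Sigma_\rho$; by (\ref{heis}) it does not depend on $\rho$. Perturbing $\varphi$ shows that the multiplicity of $W(U)$ is $\nu$ times that of $U$. Let $\delta$ be the Pl\"ucker degree of $\cQ^d_\rho$. The degree of $\pi_\rho$ is $n^{L-1}\delta$, and counting states gives
\begin{equation}
N^L=\nu\cdot d^2m\cdot n^{L-1}\delta . \label{count}
\end{equation}
Both statements follow once we know that $\delta=d^{L-2}$. This is clear for $d=1$. By Lemma \ref{lemquot}, $\delta$ depends only on $d$ and $L$. For $d\ge2$ we may therefore compute it in the periodic chain with $N=d$, and for any non-torsion $\eta$. There $n=m=1$, and by (\ref{count}) it suffices to find one eigenvalue of multiplicity one.

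Write $R(u)/\theta(u)=1+\eta\,{\sf r}(u)+O(\eta^2)$, where ${\sf r}(u)=P/u+O(1)$ by (\ref{unit}). Then
\[
\frac{w_1(\xi_j)}{\theta(\eta)\prod_{l\ne j}\theta(\xi_j-\xi_l)}=1+\eta\,{\sf H}_j+O(\eta^2),\qquad {\sf H}_j=\sum_{l\ne j}{\sf r}_{\bar j\bar l}(\xi_j-\xi_l).
\]
Split the sites into $L/N$ groups of $N$. Set $\xi_j=z_j+\varepsilon x_j$, where the $x_j$ are distinct, and the $z_j$ are equal within a group and distinct modulo $\Gamma$ between groups. As $\varepsilon\to0$, the operator $\sum_j\varepsilon x_j{\sf H}_j$ tends to $\sum P_{\bar j\bar l}$, summed over the pairs $j<l$ in the same group. The lowest eigenvalue of this sum is simple, with eigenspace $(\Lambda^N)^{\otimes L/N}$. For small $\varepsilon$, and then for small $\eta$, a linear combination of the $w_1(\xi_j)$ therefore has a simple eigenvalue. Hence $\nu=1$ in this chain. \finproof

We spell out the result for Baxter's original model, where $N=d=2$ and $n=m=1$.

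\begin{coro}\label{coroxyz}
Consider the periodic eight-vertex model with $L$ even, $\eta$ non-torsion and $\xi\in H$ arbitrary. A function $\lambda(u)$ is an eigenvalue of the transfer matrix if and only if there exist entire functions $f,\tilde f$, signs $A,B$ and numbers $x,y$ such that
\begin{gather*}
f(u+1)=Af(u),\qquad f(u+\tau)=B\mu(u)f(u),\\
\tilde f(u+1)=A\big(\tilde f(u)+xf(u)\big),\qquad \tilde f(u+\tau)=B\mu(u)\big(\tilde f(u)+yf(u)\big),\\
f(u+\tfrac\eta2)\tilde f(u-\tfrac\eta2)-f(u-\tfrac\eta2)\tilde f(u+\tfrac\eta2)=\varphi(u),\\
\lambda(u)f(u+\tfrac\eta2)=\varphi(u)f(u+\tfrac{3\eta}2)+\varphi(u+\eta)f(u-\tfrac\eta2).
\end{gather*}
The eigenvalue determines the signs and the span of $f,\tilde f$. Each of the four choices of signs accounts for $2^{L-2}$ states.
\end{coro}

\noindent\textbf{Remarks:}\\
1) The $L/2$ zeros of $f$ are Baxter's Bethe roots. The existence of the partner $\tilde f$ is the exact criterion for a solution of his equations to be physical, including solutions with repeated or singular roots.

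\smallskip
\noindent 2) For the periodic eight-vertex model with $L$ odd, the only admissible triple is $(\sigma^z,\sigma^x,1)$. Thus $Q=(Q_+,Q_-)$, with $Q_\pm(u+1)=\pm Q_\pm(u)$ and $Q_\pm(u+\tau)=\mu(u)Q_\mp(u)$. Equation (\ref{BE}) is then a quantum Wronskian relation of the kind studied in \cite{BM}. It has $2^{L-1}$ solutions, counted with multiplicity.

\smallskip
\noindent 3) For a periodic chain with $N$ dividing $L$, the space $U$ consists of scalar functions and has dimension $N$. Choose a basis in which $a$ and $b$ are triangular. The discrete Wronskian of the first $k$ basis elements is a theta function with $kL/N$ zeros, which are the nested Bethe roots.

\subsection{Eigenvectors}

Theorem \ref{thmmain} gives the dimensions of the generalized eigenspaces. At smooth points of $\cQ^d_\rho$ we can also determine their structure.

\begin{thm}\label{thmvec}
Let $\eta$ be non-torsion. Assume that inhomogeneities which are congruent modulo $\Gamma$ are equal and consecutive, as in the homogeneous chain. Let $\rho$ be admissible, and let $U$ be a solution of (\ref{BE}) which is a smooth point of $\cQ^d_\rho$. Then the generalized eigenspace of $\lambda=W(U)$ is a free module of rank $n/m$ over the local algebra of the scheme $\pi_\rho^{-1}[\varphi]$ at $U$. The joint eigenspace has dimension exactly $n/m$.
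\end{thm}

\debproof We first check that $\Sigma$ is smooth at $[\lambda]$. Let $\dot Q$ be a variation of a basis of $U$, with components in $\cF_\rho$, such that $\dot W$ is proportional to $W$. Differentiating $\sum(-1)^kW_kQ_k=0$ shows that $\dot Q$ solves Baxter's equation. By Lemma \ref{lemuni} its components lie in $U$, so the tangent vector is zero. The homeomorphism $\cQ^d_\rho\to\Sigma_\rho$ is thus an immersion, and hence a local isomorphism, at $U$.

Next we descend the $w_k$ to $\PP^{L-1}$. Let $\mathfrak S$ be the group of permutations fixing $\xi$, and $D\subset H$ a small invariant neighbourhood of $\xi$. Then $D/\mathfrak S$ is a neighbourhood of $[\varphi]$. By (\ref{ybe}) and (\ref{unit}), the operators (\ref{Sj}), combined with the permutations of the variables, define an action of $\mathfrak S$ on holomorphic maps $D\to V$. It commutes with the $w_k$ and is trivial on the fibre at $\xi$. Averaging a basis of $V$ gives an invariant frame near $\xi$, in which the $w_k$ are holomorphic on $D/\mathfrak S$. We obtain a free module over the analytic local ring $\cO_{\PP^{L-1},[\varphi]}$. Let $M$ be its direct summand belonging to $\lambda$.

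The operators $I_\alpha^{\otimes L}$ with $[I_\alpha,K]=0$ commute with all $w_k$. Two of them have group commutator $\omega^{Lm}$, a root of unity of order $n/m$. Taking determinants shows that every joint eigenspace has dimension divisible by $n/m$. By Theorem \ref{thmmain}, the $w_k$ are therefore diagonalizable for generic $\xi$. Functions vanishing on $\Sigma$ then act by zero on $M$, so $M$ is a module over the regular local ring $\cO_{\Sigma,[\lambda]}$.

Being free over the base, $M$ has depth $L-1$. By the Auslander--Buchsbaum formula it is free over $\cO_{\Sigma,[\lambda]}$, and its rank is the generic multiplicity $n/m$. Restriction to the fibre over $[\varphi]$ gives the first assertion. The local algebra of this fibre is a zero-dimensional complete intersection, so its socle has dimension one. This gives the second assertion. \finproof

For $d=1$ one has $\cQ^1_\rho=\PP(\Theta_\rho)$, which is smooth everywhere. In particular:

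\begin{coro}
Let $\eta$ be non-torsion and $\xi=0$. If $\gcd(N,L)=1$, every joint eigenspace of the periodic chain has dimension $N$. If $\gamma$ has order $N$, every joint eigenspace of the twisted chain has dimension one, for any $L$.
\end{coro}

\noindent\textbf{Remark:} In the situation of Corollary \ref{coroxyz}, Theorem \ref{thmvec} applies whenever $(x,y)\ne(0,0)$. Indeed, $U$ then determines the line $\CC f=(a-1)U+(b-1)U$, so near $U$ the variety $\cQ^2_\rho$ is an open subset of a projective bundle over $\PP(\Theta_\rho)$.

\medskip

Two questions are not answered here. At singular points of the Quot scheme, we know the multiplicity of the eigenvalue but not the number of eigenvectors. At torsion values of $\eta$, Lemma \ref{lemrig} fails and we have proved only Theorem \ref{thmbax}. Counting states there would require a resolution of the base points of the Wronski map.

\end{document}
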